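\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\db}{\bar\partial}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Orth}{\operatorname{O}}
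\newcommand{\Symp}{\operatorname{Sp}}
\newcommand{\Mp}{\operatorname{Mp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\reg}{\operatorname{reg}}

\begin{document}

\title[Regulators of Shimura curves]{Regulators of Shimura curves and periods of Siegel modular forms of weight $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Beilinson showed that the regulators of symbols of modular units form a $\Q$-structure on the Deligne cohomology of a modular curve. We prove an analogue for Shimura curves over totally real fields, where there are no modular units. It applies to Hilbert newforms of weight $2$ with trivial central character and a supercuspidal place. Syzygies among Siegel theta series give relations among special cycles, and these define an infinite family of mixed motives. We show that their regulators span a $\Q$-structure, and so have exactly the rank predicted by Beilinson. The regulator matrix is the period matrix of a theta lift to the coherent cohomology of a Hilbert--Siegel variety.
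\end{abstract}

\maketitle

\section{Introduction}

In \cite{Be}, Beilinson studies the subspace of $K_2$ of a modular curve which is spanned by symbols of modular units. He proves that its image under the regulator is a $\Q$-structure on real Deligne cohomology, and he relates the determinant of this $\Q$-structure to the value of the $L$-function at $s=2$. The first statement has two parts. The regulators span Deligne cohomology over $\R$, and they satisfy over $\Q$ all the linear relations which his conjectures predict. Ramakrishnan \cite{Ra} carried these results over to Shimura curves over $\Q$ by means of isogenies to modular Jacobians. Both proofs rest on the cusps of modular curves.

Now let $E$ be an elliptic curve over a totally real field $F$ of degree $d>1$. In the language of mixed motives \cite{Sc}, the conjecture for $L(E,2)$ concerns extensions
\begin{equation}\label{ext}
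0\longrightarrow H^1(E)\longrightarrow M\longrightarrow \Q(-2)\longrightarrow 0 .
\end{equation}
Each of them has a regulator in $\R^d$, and the integral ones should define a $\Q$-structure on $\R^d$. The Shimura curves which parametrize $E$ are compact, so Beilinson's construction is not available. Elements of $K_2$ are known for special families over cubic and quartic fields \cite{BJLR}. For a recent case of Beilinson's conjecture in rank two, and a discussion of the difficulties beyond rank one, see \cite{ABH}.

It is instructive to compare this with traces of singular moduli. Zagier's proofs of their modularity \cite{Za} use a special feature of the curve, its Hauptmodul. Bruinier and Funke \cite{BF2} replaced it by the Kudla--Millson theta kernel and its Green function. This removed the restriction on the genus, and the same integral also produced arithmetic intersection numbers.

\smallskip

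In this paper the Kudla--Millson kernel of genus two takes the place of modular units. We first describe the result for elliptic curves. The general statement is Theorem~\ref{MAIN}.

We embed a Shimura curve $X_0$ parametrizing $E$ into orthogonal Shimura varieties $X_1,X_2,X_3$ of dimensions $9,17,25$, by adding copies of a definite quadratic space of rank $8$. Restriction from $X_i$ to $X_{i-1}$ multiplies the generating series of special cycles of codimension two by a Siegel theta series. Hence every Koszul syzygy among these theta series gives a cycle on $X_3$ whose alternating restriction to $X_2$ is homologous to zero. A Massey product attaches to this cycle an extension \eqref{ext} in Nori's category of mixed motives over $F$. We write $\calP(E)$ for the $\Q$-span of the extensions obtained in this way, see Section~\ref{sec:ex}.

\begin{theorem}\label{thm:intro}
Let $E$ be a modular elliptic curve over a totally real field of degree $d>1$. Assume that its automorphic representation is supercuspidal at some finite place. Then the regulators of $\calP(E)$ form a $\Q$-structure on $\R^d$. That is, they span $\R^d$ over $\R$, and they span a space of dimension exactly $d$ over $\Q$.
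\end{theorem}

This $\Q$-structure has an automorphic description. A harmonic $1$-form on $X_0$, at any of the $d$ real places, has a theta lift to a $\db$-closed $(0,2)$-form of weight $3/2$ on the Hilbert--Siegel variety of genus two. We call a Dolbeault class \emph{rational} if it comes from a \v{C}ech cocycle of quotients of modular forms with rational Fourier coefficients, see Definition~\ref{def:b}.

\begin{theorem}\label{thm2:intro}
Under the same assumptions, the $d$ theta lifts form a basis of the multiplicity space of their isotypic component in the second Dolbeault cohomology. The basis dual to a $\Q$-basis of the regulators consists of rational classes. Thus the regulator matrix is the period matrix of the theta lifts.
\end{theorem}

Theorem~\ref{thm2:intro} is a result in arbitrary rank, for a non-tempered representation, of the kind predicted by the conjectures on motivic actions in \cite{PV,Oh,HP}.

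These results fall short of Beilinson's conjecture in three respects. We do not prove that the determinant of the regulator is the predicted multiple of $L(E,2)$. Our classes are extensions of Nori motives, and we do not show that they come from $K_2(E)$. Finally, we do not discuss integrality at bad primes. We also point out that we use a theorem of Bergeron, Millson and Moeglin \cite{BMM} which depends on Arthur's classification.

\smallskip

The idea of enlarging the quadratic space and dividing by theta series is the embedding trick of Borcherds \cite{Bo} and of Yuan, Zhang and Zhang \cite{YZZ}. Here we use its higher syzygies. The basic identity for the Schwartz form is due to Bruinier and Funke \cite{BF1}, and in higher genus to Garcia and Sankaran \cite{GS}. Garcia \cite{Ga} and Ma \cite{Ma} have related theta lifts and Borcherds products to higher Chow cycles and their regulators.

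\section{Preliminaries}

Let $F$ be a totally real field of degree $d>1$ with adele ring $\A$. We fix a cuspidal representation of $\operatorname{PGL}_2(\A)$ of parallel weight $2$ which is supercuspidal at a finite place $\fq$, and we write $\Pi$ for its Galois orbit. We use the same letter for $\pi\in\Pi$ and for its Jacquet--Langlands transfers.

\subsection{Shimura varieties}

For a real place $v$, consider the quaternion algebra which is split at $v$, ramified at the other real places, and split at all finite places other than $\fq$. Let $V^v$ be its trace zero part with the reduced norm. It has signature $(1,2)$ at $v$ and $(3,0)$ at the other real places. We identify the spaces $V^v(\A_f)$ and denote them by $V(\A_f)$. Let $P=F^8$ with the sum of squares, and put $V_i^v=V^v\oplus P^i$.

There is a tower $X_i$ of smooth projective varieties of dimension $1+8i$ over $F$ whose complex points at $v$ are
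\[
X_i^v=\SO(V_i^v)(F)\bs D_i^v\times\SO(V_i)(\A_f)/K_i .
\]
Here $D_i^v$ is the space of oriented negative planes, and $K_i$ is neat. Forms, cycles and cohomology classes are taken in the direct limit over $K_i$. We write $\omega$ for the Chern form of the tautological bundle. For $T\in\Sym_g(F)$ and a $\Q$-valued $\phi\in S(V_i(\A_f)^g)$, Kudla \cite{Ku2} defines a special cycle class $Z(T,\phi)$ of codimension $g$ over $F$. It is divisible by $\omega$ if $\det T=0$. At each $v$ it becomes the corresponding cycle for $V_i^v$, by the theory of conjugation of Shimura varieties \cite{MS}, see also \cite[\S7]{Br}.

We need two facts for $i\geq1$.
\begin{enumerate}
\item[(S1)] The groups $H^1$, $H^3$ and $H^{2,0}$ of $X_i^v$ vanish \cite{VZ}.
\item[(S2)] $\Pic(X_i^v)\otimes\C$ is spanned by the products of the divisor classes $Z(t,\phi)$ with locally constant functions (\cite[\S1]{BMM}, see also \cite[\S1.1]{Ku3}).
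\end{enumerate}

Fix a neat subgroup $K=K_\fq K^\fq\subset\SO(V)(\A_f)$ with $\pi_f^K\neq0$. Let $H$ be the $\Pi$-isotypic summand of the motive $H^1(X_{0,K})$. It has rank $2n$, where $n=\sum_{\pi\in\Pi}\dim\pi_f^K$. At smaller levels we project onto $H$ by the normalized trace, and we normalize integrals over $X_0^v$ accordingly.

We work with Nori motives over $F$ with rational coefficients \cite{HM}. Let $M$ be an extension of $\Q(-2)$ by $H$. At a real place $v$, the rational generator of $\Q(-2)$ has a unique lift $s$ to the second step of the Hodge filtration of $M$. We put $\reg_v(M)=2\pi i(s-\bar s)$. This is a real class in the Betti realization of $H$ at $v$. It lies in a fixed eigenspace of complex conjugation, of dimension $n$. The sum of these eigenspaces is the real Deligne cohomology $H_\calD$ of $H(2)$, and $\reg=(\reg_v)_v$ is Beilinson's regulator up to a universal constant.

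Let $\calE_v$ be the space of real harmonic $1$-forms in $H$ at $v$ which are invariant under the reversal of orientation on $D_0^v$. This involution is antiholomorphic, so $\calE=\bigoplus_v\calE_v$ has dimension $dn=\dim H_\calD$. Cup product and summation over $v$ define a pairing $\langle\,,\,\rangle:H_\calD\times\calE\to\R$.

\subsection{The theta correspondence}

Let $G'=\Mp_4(\A)$, with finite part $G'_f$. For a local representation $\rho$ of an orthogonal group, the maximal $\rho$-isotypic quotient of the Weil representation is $\rho\otimes\Theta(\rho)$. We use the following results. In them, a ternary space is always assumed to have the same discriminant as $V$.

\begin{enumerate}
\item[(T1)] If $\Theta(\rho)\ne0$, it has a unique irreducible quotient $\theta(\rho)$, and this determines $\rho$ \cite{Ho,GT}. The first non-zero lift of a supercuspidal representation is irreducible and supercuspidal \cite{Ku1}.
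\item[(T2)] For a local ternary space, the least genera in which $\rho$ and $\rho\otimes\det$ occur add up to $3$. At a finite place, no representation of $\Mp_4$ occurs for both ternary spaces \cite{SZ}.
\item[(T3)] Let $\rho$ be a cuspidal representation of a ternary orthogonal group whose lifts to genus $<2$ vanish. Its lift to $G'$ is cuspidal. It is non-zero if all local lifts are non-zero and the standard $L$-function of $\rho$ does not vanish at $s=3/2$ \cite{GQT}.
\item[(T4)] Suppose that the partial standard $L$-function of a cuspidal representation of $G'$, twisted by the discriminant character, has a pole at $s=3/2$. Then this representation has a non-zero lift to some ternary space (\cite[\S7]{KR}, and \cite[\S\S9--10]{Ya} for metaplectic groups).
\end{enumerate}

We have $\Orth(V)=\SO(V)\times\{\pm1\}$. By (T2) there is a sign $\eps_\fq$ such that $\pi_\fq\otimes\eps_\fq$ first occurs in genus $2$. It is the same for all $\pi\in\Pi$, because the action of $\Orth(V_\fq)$ on $S(V_\fq^g)$ is defined over $\Q$. Choose a second finite place $\fq'$. Let $\eps$ be the character of $\{\pm1\}(\A)$ with sign $\eps_\fq$ at $\fq$ and $\fq'$ and trivial elsewhere. Then $\pi\otimes\eps$ is automorphic on each $\Orth(V^v)$. By (T2) and (T3), its lift to $G'$ is cuspidal and non-zero. We denote the finite part of the lift by $\sigma(\pi)=\theta(\pi_f\otimes\eps)$.

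Let $\calS\subset S(V(\A_f)^2)$ consist of the $K$-invariant functions of parity $\eps$ which at $\fq$ lie in the sum of the $\pi_\fq\otimes\eps_\fq$-isotypic subspaces, $\pi\in\Pi$. By (T1), $\calS$ is supercuspidal as a representation of $\Mp_4(F_\fq)$. We define $\calN\subset\calS$ as the kernel of the projection onto the isotypic quotients, so that
\begin{equation}\label{quot}
\calS/\calN=\bigoplus_{\pi\in\Pi}\pi_f^K\otimes\Theta(\pi_f\otimes\eps).
\end{equation}
Finally, let $W\subset S(P(\A_f)^2)$ be the space of functions which are even at every place. The spaces $\calS$, $\calN$ and $W$ are stable under $G'_f$. They are spanned by their subspaces $\calS_\Q$, $\calN_\Q$ and $W_\Q$ of $\Q$-valued functions.

\subsection{A complex of Shimura varieties}

For $1\leq a\leq i$, write $V_i=V_{i-1}\oplus P$, where $P$ is the $a$-th copy. An element $h\in\Orth(P)(\A_f)$ gives $\tilde h=(\det h,h)\in\SO(V_i)(\A_f)$ and a morphism
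\[
j_{a,h}:X_{i-1}\longrightarrow X_i,\qquad [z,g]\longmapsto[z,g\tilde h].
\]
It depends only on the class of $h$ in $[\Orth(P)]=\Orth(P)(F)\bs\Orth(P)(\A_f)$. We give this compact space volume one and put
\[
\delta=\sum_{a=1}^i(-1)^{a-1}\int_{[\Orth(P)]}\eps(\det h)\,j_{a,h}^*\,dh .
\]
For given $K_i$ and small $K_{i-1}$, this is the pullback by a finite $\Q$-linear combination of morphisms over $F$. These combinations satisfy $\delta^2=0$. Indeed, inserting first $h$ and then $h'$ amounts to translation by $(\det hh',\,\det(h')h,\,h')$. The substitution $h\mapsto\det(h')h$ preserves the measure and the determinant, so the average does not depend on the order of insertion.

\begin{lemma}\label{heegner}
The $\Pi$-isotypic component of $\delta:\Pic(X_1^v)_\Q\to\Pic(X_0^v)_\Q$ is zero.
\end{lemma}

\begin{proof}
By (S2) it suffices to consider $f\cdot Z(t,\phi\otimes w)$ with $\phi\in S(V(\A_f))$ and $w\in S(P(\A_f))$. We may assume that $\phi$ has a parity $\eps'$ which is trivial on the rational element $-1$. We may also assume that the locally constant function $f$ transforms under a character $\chi$ of $\SO(V_1)(\A_f)$ which factors through the spinor norm.

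By the pullback formula of \cite[\S3]{YZZ}, the image under $\delta$ is a linear combination of the classes $f\cdot Z(t',\phi)$. The coefficients are Fourier coefficients of the theta integral of $w$ over $[\Orth(P)]$ against the character
\[
\lambda(h)=\chi(\tilde h)\,(\eps\eps')(\det h).
\]
At every finite place, the determinant and the spinor norm are jointly surjective on the stabilizer of any vector of $P$. Unfolding therefore shows that the integral vanishes unless $\lambda=1$. In that case $\chi=1$, so that $f$ is constant and $\eps'=\eps$.

The $\pi$-component of $\phi\mapsto Z(t',\phi)$ is equivariant for $\SO(V_\fq)$. It vanishes on functions of parity $\eps_\fq$, since $\pi_\fq\otimes\eps_\fq$ does not occur in genus one.
\end{proof}

\section{Schwartz forms of genus two}

\subsection{Geometric aspects}

Consider a real quadratic space of signature $(m-2,2)$. Let $\varphi_0$ be the Gaussian and $\varphi_{KM}$ the closed $(1,1)$-form of Kudla and Millson. By \cite[Theorem 4.4]{BF1},
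\begin{equation}\label{BF}
L\varphi_{KM}=dd^c\varphi_0,
\end{equation}
where $L$ is a suitable multiple of the lowering operator and $d^c=\frac1{4\pi i}(\partial-\db)$.

In genus two, let $\fp^-$ be the space of lowering operators. It contains the operators $L_1$ and $L_2$ acting on the two variables $x_1$ and $x_2$. The spaces $\wedge^j\fp^-$ are irreducible under $\operatorname{U}(2)$. We put
\begin{align*}
\varphi&=\varphi_{KM}(x_1)\wedge\varphi_{KM}(x_2),\\
\alpha&=\varphi_0(x_2)\,d^c\varphi_0(x_1)-\varphi_0(x_1)\,d^c\varphi_0(x_2).
\end{align*}
The form $\varphi$ has scalar weight $m/2$, see \cite{KM}.

\begin{lemma}\label{trans}
There is a $\operatorname{U}(2)$-equivariant map $\nu$ from $\fp^-\otimes\det^{m/2}$ to the invariant Schwartz forms of type $(1,1)$ such that
\[
Y\varphi=dd^c\nu(Y)\quad(Y\in\fp^-),\qquad L_1\nu(L_2)-L_2\nu(L_1)=(d\alpha)^{1,1}.
\]
\end{lemma}

\begin{proof}
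In the Fock model, $\varphi_0(x_1)\varphi_{KM}(x_2)$ is a homogeneous quadratic polynomial in the positive variables belonging to $x_2$, see \cite{KM}. So it is an extreme vector in a representation of highest weight $(\frac m2,\frac m2-2)$, and it has the same weight as $L_1\otimes1$. Hence there is an equivariant map $\nu$ with
\[
\nu(L_1)=\varphi_0(x_1)\varphi_{KM}(x_2),\qquad \nu(L_2)=\varphi_{KM}(x_1)\varphi_0(x_2).
\]
The first identity holds for $Y=L_1$ by \eqref{BF}, and then for all $Y$ by equivariance. The second follows from \eqref{BF}, because $(df\wedge d^cf')^{1,1}$ is symmetric in $f$ and $f'$.
\end{proof}

\subsection{Automorphic aspects}

Let $\calA^j_k$ be the space of $(0,j)$-forms of parallel weight $k$ on $\Symp_4(F)\bs G'$, of any level and of uniform moderate growth. We regard them as equivariant maps from $\wedge^j(\bigoplus_v\fp_v^-)\otimes\det^k$ to functions. The kernel of $\db$ on $\calA^0_k$ is the space $M_k$ of holomorphic Hilbert--Siegel modular forms. We put $k_i=\frac32+4i$.

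For a Schwartz form $a$ at $v$ and $\phi\in S(V_i(\A_f)^2)$, let $\theta^v(a,\phi)$ be the theta series of $V_i^v$ formed with the Gaussian at the other real places. It is a function on $G'$ with values in the forms on $X_i^v$. By \cite{KM,Ku2},
\begin{equation}\label{KM}
[\theta^v(\varphi,\phi)]=\sum_T\,[Z(T,\phi)]\,q^T\ \in\ M_{k_i}\otimes H^4(X_i^v,\C).
\end{equation}
For $w\in W$, let $\vartheta(w)\in M_4$ be the average of the theta series of $w$ over $[\Orth(P)]$. It has rational Fourier coefficients if $w\in W_\Q$.

On $D_{i-1}^v$, each of the forms $a=\varphi,\nu,\alpha$ restricts to the corresponding form times the Gaussian of $P$. Therefore, for $\phi\in\calS$,
\begin{multline}\label{face}
\delta\,\theta^v(a,\phi\otimes w_1\otimes\dots\otimes w_i)\\
=\sum_{l=1}^i(-1)^{l-1}\vartheta(w_l)\,\theta^v(a,\phi\otimes w_1\otimes\dots\widehat{w_l}\dots\otimes w_i).
\end{multline}

For $j=0,1,2$, the highest weight of $\wedge^j\fp^-\otimes\det^{3/2}$ is
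\[
\mu_0=(\tfrac32,\tfrac32),\qquad\mu_1=(\tfrac32,-\tfrac12),\qquad\mu_2=(\tfrac12,-\tfrac32).
\]

\begin{lemma}\label{types}
{\rm(i)} Let $\rho$ be an extension to $\Orth(1,2)$ of the discrete series of weight $2$. Then $\theta(\rho)$ contains neither $\mu_0$ nor $\mu_1$, and it contains $\mu_2$ at most once. If $\rho(-1)=1$, then $\alpha$ has non-zero image in $\rho\otimes\theta(\rho)$.

{\rm(ii)} The determinant of $\Orth(3)$ does not occur in genus two. The lift of the trivial representation contains $\mu_0$ once, and neither $\mu_1$ nor $\mu_2$.
\end{lemma}

\begin{proof}
(i) The Fock space is $\C[z_1,z_2,u_1,u_2,u'_1,u'_2]$. Up to a twist by $\det^{-1/2}$, the group $\operatorname{U}(2)$ acts on $z$ by the standard representation and on $u$, $u'$ by its dual. Call a polynomial harmonic if it is killed by $\sum_j\partial_{z_j}\partial_{u_j}$ and $\sum_j\partial_{z_j}\partial_{u'_j}$. Each $\operatorname{U}(2)$-isotypic subspace is generated under $\mathfrak{o}(1,2)$ by its harmonic elements \cite[\S3]{Ho}.

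After removing the twist, the three types become $(2,2)$, $(2,0)$ and $(1,-1)$. The first has no harmonic polynomials. Those of the second are spanned by the $z_iz_j$, which are fixed by $\SO(2)$. Those of the third are the traceless combinations of the $z_iu_j$ and of the $z_iu_j'$. They form the irreducible representation $(\operatorname{sgn}\otimes\operatorname{std})\otimes\mu_2$ of $\Orth(1)\times\Orth(2)\times\operatorname{U}(2)$. The weights of $\SO(2)$ in $\rho$ are $\pm1,\pm2,\dots$, each occurring once. This gives the first assertion.

Suppose that $\rho(-1)=1$. Then $\Orth(1)$ acts by $\operatorname{sgn}^l$ on the weights $\pm l$, and this type has degree $l$ or $l+1$, whichever is even. So $\operatorname{sgn}\otimes\operatorname{std}$ is a type of minimal degree in $\rho$. By \cite[\S4]{Ho}, the corresponding harmonics inject into $\rho\otimes\theta(\rho)$. The two coefficients of $\alpha$ are non-zero multiples of $z_1u_1-z_2u_2$ and $z_1u'_1-z_2u'_2$, which are such harmonics.

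(ii) The first statement follows from (T2). The $\Orth(3)$-invariants in the Fock space are $\Sym(\fp^+)\otimes\det^{3/2}$, which gives the second.
\end{proof}

\section{The Theta Integral}

For $\eta=(\eta_v)\in\calE\otimes\C$ and $\phi\in\calS$ we consider
\begin{equation}\label{I}
I_v(\eta,\phi)=\int_{X_0^v}\theta^v(\alpha,\phi)\wedge\eta_v .
\end{equation}
On $D_0^v$ the form $\alpha$ is the vector of middle weight in the type $\mu_2$. Hence there is a unique form $\xi(\eta,\phi)\in\calA^2_{3/2}$ which takes the value $I_v(\eta,\phi)$ on $L_{1,v}\wedge L_{2,v}$ and vanishes on $\fp_v^-\wedge\fp_{v'}^-$ for $v\neq v'$. We will relate its class in $H^2(\calA_{3/2})$ to holomorphic modular forms.

Define $\delta:\Hom(W^{\otimes i},\calA^j_{k_i})\to\Hom(W^{\otimes(i+1)},\calA^j_{k_{i+1}})$ by
\[
(\delta f)(w_1,\dots,w_{i+1})=\sum_l(-1)^{l-1}\vartheta(w_l)\,f(w_1,\dots,\widehat{w_l},\dots,w_{i+1}).
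\]
It commutes with $\db$. By \eqref{face}, it agrees on theta series with the geometric $\delta$.

\begin{lemma}\label{exact}
There are $w^1,\dots,w^r\in W$ and $e_1,\dots,e_r\in\calA^0_{-4}$ such that $\sum_ae_a\vartheta(w^a)=1$. Consequently
\[
0\longrightarrow\calA^j_{k_0}\longrightarrow\Hom(W,\calA^j_{k_1})\longrightarrow\Hom(W^{\otimes2},\calA^j_{k_2})\longrightarrow\cdots
\]
is exact. The same is true for rapidly decreasing forms, and with $W$ replaced by any subspace containing the $w^a$.
\end{lemma}

\begin{proof}
Write $\Symp_4(\A)=\Symp_4(F)\,\mathfrak S\,\Omega$, where $\mathfrak S$ is a Siegel set at infinity and $\Omega\subset\Symp_4(\A_f)$ is compact. On $\mathfrak S$ the imaginary parts $y_v$ are bounded below. Let $w^0$ be the characteristic function of a sufficiently small lattice. Then the Fourier series of $\vartheta(w^0)$ differs from $1$ by at most $\frac12$ on $\mathfrak S$.

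Let $w^a$ run through the finitely many translates of $w^0$ by $\Omega^{-1}$, and put $Q=\sum_a|\vartheta(w^a)|^2$. On $\mathfrak S\Omega$ we have $Q^{1/2}\gg\prod_v(\det y_v)^2$, while every right derivative of $\vartheta(w^a)$ is $O(\prod_v(\det y_v)^2)$. So the functions $e_a=\overline{\vartheta(w^a)}/Q$ are bounded together with all derivatives. The map $f\mapsto\sum_ae_af(w^a,\dots)$ is a contracting homotopy.
\end{proof}

\begin{definition}\label{def:b}
Let $G\in\Hom(W^{\otimes3},M_{k_3})$ satisfy $\delta G=0$. By Lemma~\ref{exact} we can solve successively
\begin{equation}\label{zigzag}
\delta u=G,\qquad\delta\psi=\db u,\qquad\delta\xi=\db\psi .
\end{equation}
The form $\xi\in\calA^2_{3/2}$ is closed, and its class $b(G)\in H^2(\calA_{3/2})$ does not depend on the choices. It is enough that $G$ be defined on a subspace of $W$ containing the $w^a$. We call $b(G)$ \emph{rational} if this subspace is defined over $\Q$ and $G$ has rational Fourier coefficients on its rational elements.
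\end{definition}

Up to sign, $b(G)$ is the Dolbeault class of the \v{C}ech cocycle
\[
\frac{G(w^a,w^{a'},w^{a''})}{\vartheta(w^a)\,\vartheta(w^{a'})\,\vartheta(w^{a''})}.
\]

For $4\mid N$, let $K'(N)\subset G'_f$ be the lift of the principal congruence subgroup of level $N$ given by the theta multiplier. The space $M_k(N)$ of $K'(N)$-invariants in $M_k$ has a finite basis with rational Fourier coefficients \cite[\S\S9--10]{Sh}. We pair modular forms with the space $\Q[\Sym_2(F)]$ of finite formal sums of matrices by taking Fourier coefficients.

\begin{definition}
Let $\phi\in\calS_\Q$, let $W'\subset W_\Q$ be finite dimensional, and suppose that $K'(N)$ fixes $\phi$ and every element of $W'$. Let $c\in\Q[\Sym_2(F)]\otimes W'^{\otimes3}$ satisfy
\[
\langle\delta f,c\rangle=0\qquad\text{for all } f\in\Hom(W'^{\otimes2},M_{k_2}(N)).
\]
Then we call $\phi\otimes c$ a \emph{syzygy}. We write $\calC$ for the $\Q$-span of all syzygies.
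\end{definition}

Replacing $\phi\otimes[T]\otimes w$ by $Z(T,\phi\otimes w)$, we attach to every $c\in\calC$ a cycle class $Z(c)$ of codimension two on $X_3$. By \eqref{KM} and \eqref{face},
\begin{equation}\label{cycle}
\delta[Z(c)]=0\quad\text{in } H^4(X_2).
\end{equation}

We now construct the extension belonging to $c$. Choose levels at which $Z(c)$ and the maps $\delta$ are defined. The complex
\[
R\Gamma(X_3)\xrightarrow{\ \delta\ }R\Gamma(X_2)\xrightarrow{\ \delta\ }R\Gamma(X_1)\xrightarrow{\ \delta\ }R\Gamma(X_0),
\]
starting in degree zero, defines an object of the derived category of Nori motives, with the usual Hodge realization \cite{CG,Tu}. Let $\mathsf M$ be its fourth cohomology. The weight spectral sequence degenerates at the second page. By (S1) we obtain
\[
\mathsf W_1\mathsf M=H^1(X_0),\qquad
\mathsf M/\mathsf W_2\mathsf M=\ker\big(H^4(X_3)\to H^4(X_2)\big).
\]
Moreover, $\mathsf W_2\mathsf M$ is the quotient of the relative group $H^2(X_1,X_0)$ by the image of $H^2(X_2)$.

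The relative group is an extension of $\ker(H^2(X_1)\to H^2(X_0))$ by $H^1(X_0)$. Since $H^2(X_1)=\Pic(X_{1,\bar F})\otimes\Q(-1)$, this extension is given by the map $\delta$ from divisor classes on $X_1$ to the Jacobian of $X_0$. By Lemma~\ref{heegner}, its pushout to $H$ splits. The splitting is unique for reasons of weight, and hence defined over $F$. The resulting map $H^2(X_1,X_0)\to H$ kills the image of $H^2(X_2)$, again by weights. Thus the projection $H^1(X_0)\to H$ extends uniquely to a morphism
\[
p:\mathsf W_2\mathsf M\longrightarrow H .
\]
We push $\mathsf M$ out along $p$. By \eqref{cycle} we can then pull back along the class of $Z(c)$. The result is independent of the levels and linear in $c$. We denote it by
\[
\kappa(c)\in\Ext^1(\Q(-2),H),\qquad\text{and put}\qquad\calP=\kappa(\calC).
\]

\begin{theorem}\label{MAIN}
{\rm(i)} The space $\reg(\calP)$ is a $\Q$-structure on $H_\calD$. It is stable under the rational Hecke algebra of level $K$.

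{\rm(ii)} The theta integral $\eta\mapsto[\xi(\eta,\cdot)]$ is an isomorphism
\[
\calE\otimes\C\longrightarrow\Hom_{G'_f}\big(\calS/\calN,\,H^2(\calA_{3/2})\big).
\]
If $\langle\reg(\calP),\eta\rangle\subset\Q$, then $[\xi(\eta,\phi)]$ is rational for every $\phi\in\calS_\Q$.
\end{theorem}

\begin{proof}
We reduce the theorem to four propositions, which are proved in the next section.

Let $\calT$ be the space of $G'_f$-equivariant maps $G$ from $\calS\otimes W^{\otimes3}$ to the cusp forms in $M_{k_3}$ such that $\delta G(\phi)=0$ for all $\phi\in\calS$. Each $G\in\calT$ defines a functional $\langle G,\cdot\rangle$ on $\calC$. The first proposition says that the regulators are Fourier coefficients of such cusp forms.

\begin{proposition}\label{prop1}
For every $\eta\in\calE\otimes\C$ there is a $G^\eta\in\calT$ such that
\[
\langle\reg\kappa(c),\eta\rangle=\langle G^\eta,c\rangle\qquad(c\in\calC).
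\]
The form $\xi(\eta,\phi)$ is closed and represents $b(G^\eta(\phi))$.
\end{proposition}

\begin{proposition}\label{prop2}
Let $G\in\calT$ and $\phi\in\calS_\Q$. Then $b(G(\phi))=0$ if and only if $G$ vanishes on all syzygies $\phi\otimes c$.
\end{proposition}

\begin{proposition}\label{prop3}
The map in Theorem~\ref{MAIN}(ii) is well defined and bijective.
\end{proposition}

\begin{proposition}\label{prop4}
The space $\calT$ is stable under $\Aut(\C)$, acting on the Fourier coefficients of the values on $\calS_\Q\otimes W_\Q^{\otimes3}$.
\end{proposition}

Let $\calT_0\subset\calT$ consist of the $G$ which vanish on all syzygies $\phi\otimes c$ with $\phi\in\calN_\Q$. Let $\Lambda$ be its image in $\Hom_\Q(\calC,\C)$. By Proposition~\ref{prop2}, the map $b$ induces an injection
\[
\Lambda\longrightarrow\Hom_{G'_f}\big(\calS/\calN,H^2(\calA_{3/2})\big).
\]
By Propositions~\ref{prop1}, \ref{prop2} and \ref{prop3}, the $G^\eta$ lie in $\calT_0$, and their classes fill the right hand side. Hence
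\[
\calE\otimes\C\longrightarrow\Lambda,\qquad\eta\longmapsto\langle\reg\kappa(\cdot),\eta\rangle,
\]
is an isomorphism.

Since this map is injective and $\dim\calE=\dim H_\calD$, the pairing between $H_\calD$ and $\calE$ is perfect, and $\reg(\calP)$ spans $H_\calD$ over $\R$. By Proposition~\ref{prop4}, the finite dimensional space $\Lambda$ is stable under $\Aut(\C)$. So it has a basis of $dn$ functionals with rational values. The kernel of $\reg\circ\,\kappa$ is their common kernel, and therefore $\dim_\Q\reg(\calP)=dn$. Thus $\reg(\calP)$ is a $\Q$-structure.

A Hecke operator $t$ of level $K$ acts on $\calS_\Q$ and commutes with $G'_f$, so it acts on $\calC$. If $t^\vee$ is its adjoint, then $\xi(\eta,t\phi)=\xi(t^\vee\eta,\phi)$. By Propositions~\ref{prop1} and \ref{prop2}, we get $\reg\kappa(tc)=t\reg\kappa(c)$. This proves (i).

Finally, suppose that $\langle\reg(\calP),\eta\rangle\subset\Q$, and let $\phi\in\calS_\Q$. Choose $W'$ whose complex span contains the $w^a$, and choose $N$ as in the definition of a syzygy. Then $G^\eta(\phi)$ pairs rationally with the annihilator of $\delta\Hom(W'^{\otimes2},M_{k_2}(N))$. So on $W'^{\otimes3}$ we have $G^\eta(\phi)=G_0+\delta f$ with $f$ holomorphic and $G_0$ rational. It follows that $\delta G_0=0$ and $[\xi(\eta,\phi)]=b(G_0)$.
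\end{proof}

\section{Regulators and Dolbeault Classes}

We now prove Propositions~\ref{prop1} to \ref{prop4}. We begin with a formula for the regulator. Fix a place $v$ and $\eta\in\calE_v$, and drop $v$ from the notation.

By the $\partial\db$-lemma, every real $(1,1)$-form $\mu$ on $X_i$ with $dd^c\mu=0$ can be written as
\begin{equation}\label{aeppli}
\mu=h+(d\beta)^{1,1},
\end{equation}
with a closed real $(1,1)$-form $h$ and a real $1$-form $\beta$. To see this, solve $\partial\db\beta^{1,0}=\partial\mu$. For $i=1$ we put
\[
\Gamma(\mu)=\int_{X_0}\delta\beta\wedge\eta .
\]
This is well defined, and it vanishes on closed forms. Indeed, if $(d\beta)^{1,1}$ is closed, then $\partial\beta^{1,0}$ is holomorphic and hence zero. As $H^1(X_1)=0$, we get $\beta^{1,0}=\partial f$, and then $\delta\beta$ pairs to zero with the harmonic form $\eta$.

\begin{lemma}\label{reg}
Let $c\in\calC$, and let $\zeta$ be a closed real $(2,2)$-form representing $Z(c)$. Write $\delta\zeta=dd^c\mu$ with a real $(1,1)$-form $\mu$ on $X_2$. Then
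\[
\langle\reg_v\kappa(c),\eta\rangle=\Gamma(\delta\mu).
\]
\end{lemma}

\begin{proof}
Classes in $\mathsf M$ are represented by tuples $(a_3,a_2,a_1,a_0)$, where $a_i$ is an $(i+1)$-form on $X_i$, $da_3=0$, and $\delta a_i=da_{i-1}$. Write $\delta\mu=h+(d\beta)^{1,1}$. Since $X_0$ is a curve, the tuple
\[
s=\Big(\zeta,\ \frac{\partial\mu}{2\pi i},\ -\frac{\partial\beta^{1,0}}{2\pi i},\ 0\Big)
\]
is a cocycle. It lies in the second step of the Hodge filtration. Adding the coboundaries $(0,-d\mu,-\delta\mu,0)$ and $(0,0,d\beta,\delta\beta)$, we see that $2\pi i(s-\bar s)$ is cohomologous to $(0,0,-h,\delta\beta)$.

Decompose $\delta\beta=\beta_0+df+d^cf'$ with $\beta_0$ harmonic. The class of $(0,0,-h,d^cf')$ is real and lies in the first step of the Hodge filtration. So it is killed by $p$, because $H$ has weight one. Hence $\reg_v\kappa(c)$ is the projection of $\beta_0$ to $H$. The lemma follows, since $\int\beta_0\wedge\eta=\int\delta\beta\wedge\eta$.
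\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop1}]
By linearity we may assume that $\eta\in\calE_v$. The $\partial\db$-lemma has a linear solution operator built from the Green operator of the invariant metric. It is continuous on smooth forms and commutes with change of level. Using it to define $\beta$, we extend $\Gamma$ to a functional on all $(1,1)$-forms on $X_1$ which is continuous at each level.

By \eqref{aeppli} and $\delta^2=0$, the functional $\Gamma\circ\delta$ vanishes on the $dd^c$-closed $(1,1)$-forms on $X_2$. The same solution operator therefore gives a functional $\Gamma'$ on the $(2,2)$-forms on $X_2$, continuous at each level, with
\begin{equation}\label{Gamma}
\Gamma'\circ dd^c=\Gamma\circ\delta .
\end{equation}
Then $\gamma=\Gamma'\circ\delta$ vanishes on $dd^c$-exact forms, so it defines a functional on $H^{2,2}(X_3)$. By Lemma~\ref{reg},
\begin{equation}\label{gamma}
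\langle\reg_v\kappa(c),\eta\rangle=\gamma([Z(c)]).
\end{equation}

We claim that $\Gamma'$ can be chosen so that $\gamma$ vanishes on $\omega H^2(X_3)$. Let $D$ be a closed real $(1,1)$-form on $X_3$ with $\delta[\omega D]=0$. By the hard Lefschetz theorem on $X_2$, we have $\delta D=dd^cf$. Then $\delta f$ is pluriharmonic, hence locally constant, and so
\[
\gamma(\omega D)=\Gamma(\delta f\cdot\omega)=0 .
\]
It follows that $\gamma=e\circ\delta$ on $\omega H^2(X_3)$ for some linear functional $e$ on $H^4(X_2)$. We subtract from $\Gamma'$ the composition of $e$ with harmonic projection. This preserves \eqref{Gamma} and proves the claim.

For $\phi\in\calS$ we now put
\begin{align*}
G^\eta(\phi)(w_1,w_2,w_3)&=\gamma\big(\theta(\varphi,\phi\otimes w_1\otimes w_2\otimes w_3)\big),\\
u(w_1,w_2)&=\Gamma'\big(\theta(\varphi,\phi\otimes w_1\otimes w_2)\big),\\
\psi(w_1)&=\Gamma\big(\theta(\nu,\phi\otimes w_1)\big).
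\end{align*}
By \eqref{KM}, $G^\eta$ is an equivariant map to holomorphic forms. Their singular Fourier coefficients vanish by the claim. By equivariance this holds at all cusps, so they are cusp forms. The formula for the regulator is \eqref{gamma}.

The forms $u$ and $\psi$ have uniform moderate growth, since $\Gamma$ and $\Gamma'$ are continuous. By \eqref{face} we have $\delta u=G^\eta(\phi)$, and in particular $G^\eta\in\calT$. The lowering operators at the places other than $v$ kill the Gaussians. So Lemma~\ref{trans}, \eqref{Gamma} and \eqref{face} give $\db u=\delta\psi$. In the same way, $\db\psi(w)$ is supported on $\wedge^2\fp_v^-$, and its value on $L_1\wedge L_2$ is
\[
\Gamma\big((d\theta(\alpha,\phi\otimes w))^{1,1}\big)=\int_{X_0}\delta\theta(\alpha,\phi\otimes w)\wedge\eta=\vartheta(w)\,I_v(\eta,\phi).
\]
Hence $\db\psi=\delta\xi(\eta,\phi)$. This is \eqref{zigzag}.
\end{proof}

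Let $\calA^{sc}$ be the direct summand of the complex $\calA_{3/2}$ on which $\Mp_4(F_\fq)$ acts by supercuspidal representations. Its elements have vanishing constant terms, so they are rapidly decreasing \cite[I.2.18]{MW}. Thus $\calA^{sc}$ is also the supercuspidal summand of the complex of rapidly decreasing forms. Since $\calS$ is supercuspidal at $\fq$, an equivariant map from $\calS$ to the cohomology of either complex takes values in $H^*(\calA^{sc})$.

\begin{proof}[Proof of Proposition~\ref{prop2}]
Suppose that $G$ vanishes on all syzygies $\phi\otimes c$. Choose $W'$ whose complex span contains the $w^a$, and a level $N$ for $\phi$ and $W'$. The spaces $M_{k_i}(N)$ and the map $\delta$ are defined over $\Q$. By linear algebra, $G(\phi)=\delta f$ on $W'^{\otimes3}$ with $f$ holomorphic. Taking $u=f$ in \eqref{zigzag}, we get $b(G(\phi))=0$.

Conversely, suppose that $b(G(\phi))=0$. Since $G$ is cuspidal, we can solve \eqref{zigzag} with rapidly decreasing forms. The resulting class in rapidly decreasing cohomology depends equivariantly on $\phi$. So it lies in $H^2(\calA^{sc})$, and it vanishes there. Thus $\xi=\db\psi_0$ with $\psi_0$ rapidly decreasing.

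For each $w$, the form $\psi(w)-\vartheta(w)\psi_0$ is then a closed square integrable $(0,1)$-form of weight $11/2$. The canonical bundle has weight $3$, and the curvature in weight $11/2-3$ is a positive multiple of the complete K\"ahler form. By the $L^2$ existence theorem \cite[VIII.6.1]{De}, we can write
\[
\psi(w)-\vartheta(w)\psi_0=\db u_1(w)
\]
with $u_1(w)$ smooth of finite level. Choosing a basis of $W$, we make $u_1$ linear. Then $f=u-\delta u_1$ is holomorphic. It takes values in $M_{k_2}$ by Koecher's principle, and $\delta f=G(\phi)$.

Let $\phi\otimes c$ be a syzygy with data $W'$ and $N$. Averaging the values of $f$ on $W'^{\otimes2}$ over $K'(N)$ does not change $\delta f$ on $W'^{\otimes3}$. Hence $\langle G(\phi),c\rangle=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop3}]
Fix $\pi\in\Pi$. We first determine the cusp forms on $G'$ with finite part $\sigma(\pi)$. The partial $L$-function in (T4) of an irreducible space $\sigma'$ of such forms is
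\[
L^S(s,\pi)\,\zeta_F^S(s+\tfrac12)\,\zeta_F^S(s-\tfrac12),
\]
which has a pole at $s=3/2$. So $\sigma'$ has a non-zero lift to a ternary space $V'$. By (T2) we have $V'(\A_f)\simeq V(\A_f)$. Hence $V'$ has signature $(1,2)$ at a set $R$ of real places of odd cardinality, and signature $(3,0)$ at the others.

The lift is cuspidal, since the supercuspidal representation $\sigma'_\fq$ does not occur for a space of dimension one. By (T1), its constituents have finite part $\pi_f\otimes\eps$. By adjointness, $\sigma'$ is not orthogonal to the lift of such a constituent. Consequently the $\sigma(\pi)$-isotypic cusp forms are spanned by the lifts of the extensions of $\pi$ to the groups $\Orth(V')$ with finite part $\pi_f\otimes\eps$. By multiplicity one for $\SO(V')$ and (T1), each of these lifts is irreducible or zero.

By Lemma~\ref{types}, none of these lifts contributes to $\calA^1_{3/2}$, and only those with $|R|=1$ contribute to $\calA^2_{3/2}$. For $R=\{v\}$ the signs at the definite places must be trivial, and then so is the sign at $v$. So there is only one such lift, and it contributes at most once. We have shown:
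\begin{equation}\label{mult}
\begin{gathered}
\text{$\sigma(\pi)$ does not occur in the cuspidal $(0,1)$-forms of weight $3/2$,}\\
\text{and it occurs at most $d$ times in the cuspidal $(0,2)$-forms.}
\end{gathered}
\end{equation}

On cusp forms of a fixed level, the $\db$-Laplacian has compact resolvent. Hence $H^2(\calA^{sc})$ is represented by harmonic cusp forms, and it is a semisimple $G'_f$-module. By \eqref{quot}, (T1) and \eqref{mult},
\[
\dim\Hom_{G'_f}\big(\calS/\calN,H^2(\calA_{3/2})\big)\leq d\sum_{\pi\in\Pi}\dim\pi_f^K=dn .
\]
The integral \eqref{I} is a sum of theta lifts from the representations $\pi\otimes\eps$ of $\Orth(V^v)$. It therefore vanishes for $\phi\in\calN$, and our map is well defined. It remains to show that it is injective.

Let $\eta_v\neq0$. The $\pi$-component of $\eta_v$ is the tensor product of a vector in $\pi_f^K$ with the embedding of the type $\operatorname{sgn}\otimes\operatorname{std}$ into $\pi_v$. The global lift is non-zero by (T3), and by (T1) it is a multiple of the product of the local quotient maps. By Lemma~\ref{types}, these are non-zero on $\alpha$ and on the Gaussians. Hence $I_v(\eta,\phi)\neq0$ for some $\phi\in\calS$.

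If $\xi(\eta,\phi)$ were exact, it would have a primitive in $\calA^{sc}$. Project this primitive orthogonally to the isotypic spaces of the $\sigma(\pi)$. The projection commutes with $\db$ and fixes $\xi(\eta,\phi)$, but it kills the primitive by \eqref{mult}. This contradicts $\xi(\eta,\phi)\neq0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop4}]
We argue as McGraw \cite{Mc} does in genus one. Let $s\in\Aut(\C)$ and $G\in\calT$. The spaces of cusp forms are stable under $s$ by \cite[\S\S9--10]{Sh}, and $s$ commutes with $\delta$. We have to show that $G^s$ is equivariant.

Let $\theta_1:S(\A_f^2)\to M_{1/2}$ be the theta map of the form $x^2$. It is equivariant, and $\theta_1^s=\theta_1$. The product $G\theta_1$ maps a subrepresentation of the Weil representation of an even dimensional space to forms of integral weight. On both sides the action factors through $\Symp_4(\A_f)$, and on both sides
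\[
(g\cdot x)^s=(t_sgt_s^{-1})\cdot x^s ,
\]
where $t_s$ is the diagonal similitude given by the cyclotomic character of $s$. For modular forms this is Shimura's reciprocity law \cite[\S10]{Sh}. For the Weil representation it holds because $s$ rescales the additive character by the cyclotomic character. Hence $(G\theta_1)^s=G^s\theta_1$ is equivariant. Dividing by a non-zero value of $\theta_1$, we see that $G^s$ is equivariant.
\end{proof}

\section{Example}\label{sec:ex}

We deduce the theorems of the introduction. Let $E$ be as in Theorem~\ref{thm:intro}, so that $\Pi=\{\pi\}$. By Faltings' isogeny theorem, $H=H^1(E)\otimes U$ for a rational vector space $U$ with $U\otimes\C\simeq\pi_f^K$. The Hecke algebra of level $K$ acts on $H$ through all of $\operatorname{End}(U)$. Let $\calP(E)$ be the span of the images of $\calP$ under all linear forms on $U$.

We have $H_\calD=\R^d\otimes U$. A $\Q$-structure on this space which is stable under $\operatorname{End}(U)$ is the tensor product of $U$ with a $\Q$-structure on $\R^d$. Applied to $\reg(\calP)$, this shows that $\reg(\calP(E))$ is a $\Q$-structure, which is Theorem~\ref{thm:intro}. Removing the factor $U$ from both sides of Theorem~\ref{MAIN}(ii) gives Theorem~\ref{thm2:intro}.

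For a concrete case, take
\[
E:\ y^2=x^3+5x+5,\qquad\Delta=-2^4\cdot5^2\cdot47 .
\]
This curve has no complex multiplication. It has potentially good reduction at $5$, where inertia acts through a cyclic group of order $6$. Since $5\equiv-1\pmod 6$, the local representation is supercuspidal, and it remains so over unramified extensions of odd degree. The curve is modular over every totally real field \cite{Di}. So Theorem~\ref{thm:intro} applies over every totally real $F\neq\Q$ which has an unramified prime of odd degree above $5$. No assumption on the Galois group of $F$ is needed.

\section{Extensions}

We close with two questions which we have not been able to settle.

\subsection{The determinant}

Theorem~\ref{thm:intro} defines a regulator in $\R^\times/\Q^\times$, which may a priori depend on the auxiliary place $\fq'$. Beilinson's conjecture suggests that it is proportional to $L(E,2)$. This value does enter the construction, since the Rallis inner product formula \cite{GQT} expresses the Petersson norms of the forms $\xi(\eta,\phi)$ through it. However, the norms control only the product of our period matrix with the period matrix of the Serre dual cohomology group. One would need an independent computation of the second determinant.

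\subsection{Newforms without a supercuspidal place}

The hypothesis at $\fq$ enters through the complex $\calA^{sc}$, which lets us ignore the continuous spectrum. Without it, one has to control the Eisenstein contribution to $H^2(\calA_{3/2})$ for the representations $\sigma(\pi)$. We expect Theorem~\ref{MAIN} to hold for every newform of trivial central character which occurs on a Shimura curve.

\end{document}
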